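\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bfv}{\mathbf v}
\newcommand{\one}{\mathbf 1}
\newcommand{\inff}{\mathfrak i}
\newcommand{\mc}{\mathcal}

\title{Sharp bounds for maximal operators with\\ multi-parameter cinematic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $(d-1)$-parameter maximal operator of Chen, Guo and Yang is bounded on $L^p(\R^2)$ if and only if $p>d$, and we determine its $L^p\to L^q$ range up to the boundary. Both results come from an estimate for averages over curves with respect to fractal measures. The same estimate proves a conjecture of Ham, Ko and Lee, and answers a question about polynomial curves without linear terms.
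\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a smooth bump function $\varphi$ on $\R$. By the work of Bourgain \cite{Bou86} and Marletta and Ricci \cite{MR98}, the operator
\[
\sup_{|u|\le 1}\Big|\int_\R f(x-\theta,y-u\theta^2)\varphi(\theta)\,d\theta\Big|
\]
is bounded on $L^p(\R^2)$ precisely for $p>2$. The exponent comes from the fact that one free parameter suffices to send the curve attached to $(x,y)$ through a prescribed point. With $d-1$ free parameters one can also prescribe $d-2$ derivatives at that point, and this rules out $p\le d$. We will show that, under the curvature condition of Chen, Guo and Yang \cite{CGY}, there is no other obstruction.

Take $d\ge2$ and $\bfv\in\R^{d-1}$. For smooth functions $\gamma$ and $\chi$, define
\begin{equation}\label{eq:M}
\mc Mf(x,y):=\sup_{\bfv}\Big|\int_\R f\big(x-\theta,\,y-\gamma(x,y;\theta;\bfv)\big)\chi(x,y;\theta;\bfv)\,d\theta\Big|.
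\end{equation}
We assume either that $\chi$ has compact support, or that $\gamma,\chi$ do not depend on $(x,y)$ and $\chi$ has compact support in $(\theta;\bfv)$. With $u=(x,y,\bfv)\in\R^{d+1}$ and $t=x-\theta$, the curve in \eqref{eq:M} is the graph of $h_u(t):=y-\gamma(x,y;x-t;\bfv)$. The \emph{cinematic curvature condition} reads
\begin{equation}\label{eq:cin}
\det\,\partial_u\big(h_u(t),h_u'(t),\dots,h_u^{(d)}(t)\big)\neq0.
\end{equation}
This is assumption (H3) of \cite{CGY}. In the translation invariant case it is their $(d-1)$-parameter cinematic curvature condition. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\chi\not\equiv0$, and assume \eqref{eq:cin} on the support of $\chi$. Then $\mc M$ is bounded on $L^p(\R^2)$ if and only if $p>d$. Moreover, for $1\le p\le q<\infty$, it is bounded from $L^p(\R^2)$ to $L^q(\R^2)$ if
\begin{equation}\label{eq:triangle}
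\frac1p<\frac2q,\qquad \frac{d+1}{p}<1+\frac1q,
\end{equation}
and it is unbounded if one of these inequalities holds with $>$ in place of $<$.
\end{theorem}

The exponents fill the triangle with vertices $(0,0)$, $(\frac1d,\frac1d)$ and $(\frac2{2d+1},\frac1{2d+1})$. We do not decide what happens on its two off-diagonal edges.

For $d=2$ the $L^p$ bound is due to Sogge \cite{Sog91} and Mockenhaupt, Seeger and Sogge \cite{MSS93}. For circles, the triangle was found by Schlag \cite{Sch97}; see also \cite{SS97,Lee03}. For $d\ge3$, the first results concerned ellipses \cite{LLO}. Chen, Guo and Yang \cite{CGY} proved boundedness for large $p$. By combining their local smoothing estimate with the work of Zahl \cite{Zah}, they reached $p>d+1$ in the translation invariant case, and left open whether this is sharp. Chang, Chen, Guo, Shen, Yang and Zahl \cite{Nik} recently proved the range $p>d+1$ for general $\gamma$, and posed the optimal range as an open problem.

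It was known from \cite{Zah} that $p\ge d$ is necessary. The range $p>d$ was known for axis-parallel ellipses \cite{CGY,PYZ}, and in \cite{Zah} for translation invariant families satisfying an additional transversality condition. That condition asks that the matrix $\partial_{\bfv}(h_u,\dots,h_u^{(d-1)})$ have full rank everywhere. It already fails for $\gamma=v_1\theta+v_2\theta^3$ at $\theta=0$.

\medskip

Next we state a more general theorem, formulated with fractal measures as in Ham, Ko and Lee \cite{HKL}. Let $d\ge1$, let $\mc U\subset\R^{d+1}$ be a closed ball, and let $h_u(t)$ be smooth in $(u,t)$ near $\mc U\times[0,1]$, with
\begin{equation}\label{eq:bilip}
\sum_{i=0}^d|h_u^{(i)}(t)-h_{u'}^{(i)}(t)|\simeq|u-u'|,\qquad u,u'\in\mc U,\ t\in[0,1].
\end{equation}
Locally this is the same as \eqref{eq:cin}. Put
\[
Af(u):=\int_\R f(t,h_u(t))\chi(u,t)\,dt,
\]
where $\chi$ is Borel, vanishes for $t\notin[0,1]$, and satisfies $|\partial_t^N\chi|\le C_N$ for all $N\geq 0$. No regularity in $u$ is required. Let $\mc F_\alpha$ be the set of Borel measures $\mu$ on $\mc U$ with $\mu(B_r)\le r^\alpha$ for all balls $B_r$ of radius $r$. Denote
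\begin{equation}\label{eq:kappa}
s:=d+1-\alpha,\qquad \kappa_j:=\sum_{i=1}^j(i-s)_+ .
\end{equation}

\begin{theorem}\label{thm:fractal}
Let $1<\alpha\le d+1$ and $1\le p\le q<\infty$. If
\begin{equation}\label{eq:region}
\frac1p<\frac\alpha q\qquad\text{and}\qquad\frac{j+1}p<1+\frac{\kappa_j}q\quad\text{for }0\le j\le d,
\end{equation}
then $\|Af\|_{L^q(\mu)}\lesssim\|f\|_{L^p(\R^2)}$ uniformly in $\mu\in\mc F_\alpha$. If $\chi\not\equiv 0$ is continuous and one of the inequalities \eqref{eq:region} holds with $>$ in place of $<$, then there is no such bound.
\end{theorem}

For $p=q$, condition \eqref{eq:region} says that $p>d+2-\alpha$. In particular, for an integer $1\le s\le d-1$ and any submersion $\Phi:\mc U\to\R^{d+1-s}$, the supremum of $|Af|$ over the fibers of $\Phi$ is bounded on $L^p$ for $p>s+1$. This is the extension anticipated in \cite{Zah}, with no transversality assumption.

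Circles correspond to $d=2$, and then \eqref{eq:region} is the region $\mc P_2(\alpha)$ of \cite{HKL}. We therefore obtain their conjecture, which they proved for $\alpha\ge3-\sqrt3$; see \cite{PW} for a recent discussion of the remaining range.

\begin{corollary}\label{cor:HKL}
Let $1<\alpha\le3$, and let $\mu$ be a measure on $\R^2\times(1,2)$ with $\mu(B_r)\le r^\alpha$. The operator that sends $f$ to its mean over the circle with center $\mathbf x$ and radius $r$ is bounded from $L^p(\R^2)$ to $L^q(d\mu(\mathbf x,r))$ whenever $p\le q<\infty$ satisfy \eqref{eq:region} with $d=2$.
\end{corollary}

Our last result concerns a family whose cinematic curvature vanishes on a hypersurface. Define
\[
\mc Nf(x,y):=\sup_{u_2,\dots,u_d\in\R}\int_0^1\big|f(x-\theta,\,y-u_2\theta^2-\dots-u_d\theta^d)\big|\,d\theta .
\]
It is asked in \cite{CGY} whether this operator, with bounded coefficients, is bounded on some $L^p$ with $p<\infty$. The authors note that their method handles $d=3$.

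\begin{theorem}\label{thm:poly}
For every $d\ge2$, the operator $\mc N$ is bounded on $L^p(\R^2)$ if and only if $p>d$.
\end{theorem}

Let us describe the proof, which uses neither decoupling nor polynomial partitioning. To a hypothetical counterexample we attach a function $H$ that records the entropy of $t,h_u(t),\dots,h_u^{(d)}(t)$, each measured at its own scale. This function is Lipschitz and submodular. The scales of tangency rectangles form two-dimensional planes in its domain. At almost every point of such a plane, submodularity forces $H$ to have a blow-up that is linear also in the transverse directions. There, two consecutive derivatives of $h_u$ behave like a planar set under projection, and the theorems of Kaufman \cite{Kau68} and Falconer \cite{Fal82} constrain the slopes of $H$. A minimum principle turns these constraints into a global lower bound.

Several ingredients have precedents. Anisotropic boxes of jets are central in \cite{Zah} and \cite{GGW}. Multiscale entropy and branching profiles are used in \cite{HS12,KS19}, and \cite{L6} combines mutual information with local projection estimates for a different problem. Lemma \ref{lem:blowup} is modeled on the bound for the defect measure in kinetic formulations \cite{LPT94}, and Proposition \ref{prop:comparison} on comparison arguments for viscosity solutions \cite{CL83}. The splitting into an $L^1$ part and an $L^2$ part in Section \ref{sec:final} goes back to \cite{Bou86}.

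\medskip
\noindent{\bf Notation.}
\begin{enumerate}
\item Implicit constants may depend on $d$, $h$, the bounds for $\chi$, and the exponents, but not on $\mu$ or $\delta$. Upper bounds are stated as a priori estimates.
\item For vectors, $\le$, $\vee$ (maximum) and $\wedge$ (minimum) are taken coordinatewise, and $\one=(1,\dots,1)$.
\item We set $w_i:=\min\{1,(i+1-s)_+\}$ for $0\le i\le d$. Thus $w_0+\dots+w_{k-1}=(k-s)_+$ and $\sum_i w_i=\alpha$.
\end{enumerate}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:fractal}}

Let $Q_k$ be the Littlewood--Paley projection in the \emph{second} variable. It is given by convolution with $2^k\phi(2^k\cdot)$, where $\widehat\phi$ is smooth, real, even and supported in $\{1/2\le|\cdot|\le2\}$. In this section and the next we assume the following proposition, whose proof occupies Sections \ref{sec:profile}--\ref{sec:final}.

\begin{proposition}\label{prop:key}
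Let $d\ge1$, $1\le\alpha\le d+1$, $\mu\in\mc F_\alpha$, $1\le p\le q<\infty$ and $k\ge1$.
\begin{enumerate}
\item[(a)] If \eqref{eq:region} holds with $\le$ in place of $<$, then $\|AQ_kf\|_{L^q(\mu)}\lesssim_\epsilon2^{\epsilon k}\|f\|_p$ for every $\epsilon>0$.
\item[(b)] If \eqref{eq:region} holds, then $\|AQ_kf\|_{L^q(\mu)}\lesssim2^{-ck}\|f\|_p$ for some $c>0$.
\end{enumerate}
\end{proposition}

The case $\alpha=1$ of (a) is essentially the theorem of Zahl \cite{Zah}, and for large $p=q$ part (b) can be deduced from the local smoothing estimates in \cite{CGY,Nik}. We will not need these results.

\subsection{Upper bounds}

H\"older's inequality gives $|AQ_{\le0}f|\lesssim\|f\|_p$. Summing (b) over $k$ proves the bound in Theorem \ref{thm:fractal}.

For Theorem \ref{thm:main}, a partition of unity and an affine change in $t$ allow us to assume \eqref{eq:bilip}. Linearize the supremum by a Borel function $\bfv(x,y)$. The image of Lebesgue measure under $(x,y)\mapsto(x,y,\bfv(x,y))$ is a bounded multiple of a measure in $\mc F_2$. For $\alpha=2$ we have $\kappa_d=1$ and $\kappa_j=0$ for $j<d$. Since $p\le q$, condition \eqref{eq:region} reduces to \eqref{eq:triangle}, and for $p=q$ it reduces to $p>d$. In the translation invariant case we sum over unit squares, using $p\le q$.

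Corollary \ref{cor:HKL} follows by the same localization, since short circular arcs are, after a rotation, graphs satisfying \eqref{eq:cin}.

\subsection{Examples}

Fix an interior point $(u_0,t_0)$ where the amplitude does not vanish, and write $g=h_u-h_{u_0}$. For small $\ell$, let $f_j$ be the indicator function of
\[
\{(t,y):|t-t_0|\le\ell,\ |y-h_{u_0}(t)|\le C\ell^j\},
\]
and let $f_*$ be that of the $C\ell$-neighborhood of a fixed short arc of the graph of $h_{u_0}$ around $t_0$.

Consider Theorem \ref{thm:fractal} first. The numbers $g^{(i)}(t_0)$, $0\le i\le d$, are local coordinates for $u$. Let $\mu$ be the uniform measure on the box $|g^{(i)}(t_0)|\le c\,\ell_i$, with total mass $\prod_i\ell_i^{w_i}$. Then
\[
\mu(B_r)\lesssim\prod_i\ell_i^{w_i}\min\{1,r/\ell_i\}\le r^\alpha .
\]
For $\ell_i=\ell^{(j-i)_+}$ the mass is $\ell^{\kappa_j}$ and $|Af_j|\gtrsim\ell$ on the box, so a uniform bound forces $\ell^{1+\kappa_j/q}\lesssim\ell^{(j+1)/p}$. For $\ell_i=\ell$, the function $f_*$ gives $\ell^{\alpha/q}\lesssim\ell^{1/p}$.

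Now consider Theorem \ref{thm:main}, with $u_0=(x_0,y_0,\bfv_0)$. By \eqref{eq:cin}, the $d-1$ functions $\partial_{v_k}h_{u_0}$ are linearly independent on every interval near $t_0$. Their Wronskian therefore cannot vanish on an interval, and after moving $t_0$ we may assume that it is nonzero at $t_0$. The implicit function theorem gives a smooth $\bfv(x,y)$ near $(x_0,y_0)$ for which
\[
g(t_0)=\dots=g^{(d-2)}(t_0)=0 .
\]
By \eqref{eq:cin}, the pair $(g^{(d-1)}(t_0),g^{(d)}(t_0))$ is a local coordinate system for $(x,y)$. Hence $\mc Mf_d\gtrsim\ell$ on a set of measure $\gtrsim\ell$, and $\mc Mf_*\gtrsim1$ on a set of measure $\gtrsim\ell^2$. This proves the sharpness of \eqref{eq:triangle}. Finally, the function
\[
f(t,y)=\frac{1}{|t-t_0|\log(1/|t-t_0|)}\quad\text{on }\ \{|t-t_0|<c,\ |y-h_{u_0}(t)|\le|t-t_0|^{d-1}\},
\]
extended by zero, lies in $L^p$ for $p\le d$. Its integral diverges along each of the curves chosen above with $(x,y)$ close to $(x_0,y_0)$. Truncating $f$ shows that $\mc M$ is unbounded on $L^p$ for $p\le d$.

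\section{Polynomial curves without linear terms}

Here we prove Theorem \ref{thm:poly}. Write $\gamma_{\mathbf u}(\theta)=u_2\theta^2+\dots+u_d\theta^d$. This family satisfies \eqref{eq:cin} where $u_2\ne0$, so $p>d$ is necessary by Theorem \ref{thm:main}.

Let $d<p<\infty$. Decompose the integral into the ranges $\theta\simeq2^{-i}$. After rescaling $x$, the $i$-th piece has $2^{-i}$ times the norm of the first. It thus suffices to bound $\sup_{l\in\mathbb Z}\mc S_lf$, where
\[
\mc S_lf(x,y):=\sup_{2^l\le|\mathbf u|\le2^{l+1}}\Big|\int f(x-\theta,y-\gamma_{\mathbf u}(\theta))\chi_0(\theta)\,d\theta\Big|
\]
and $\chi_0\ge0$ is smooth and supported in $(1/4,2)$. We claim that for some $c>0$,
\begin{equation}\label{eq:S0}
\|\mc S_0Q_kf\|_p\lesssim2^{-ck}\|f\|_p,\qquad k\ge1.
\end{equation}
Assume this for the moment. The term $\sup_l\mc S_lQ_{\le-l}f$ is dominated by $\int_{1/4}^2M_2f(x-\theta,y)\,d\theta$, where $M_2$ is the Hardy--Littlewood maximal operator in $y$. For the other terms, scaling in $y$ and $p\ge2$ give
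\[
\sum_l\|\mc S_lQ_{k-l}f\|_p^p\lesssim2^{-ckp}\sum_l\|Q_lf\|_p^p\lesssim2^{-ckp}\|f\|_p^p,
\]
and we may sum over $k$.

By translation invariance and the rapid decay of $\phi$, it is enough to prove \eqref{eq:S0} with the left side restricted to $[0,1]^2$. Linearize the supremum by $\mathbf u(x,y)$. The bound $O(1)$ on $L^\infty$ is trivial, so by interpolation we need the bound $2^{\epsilon k}$ on $L^d$ and the bound $2^{-ck}$ on $L^{d+1}$.

For the first, freeze $x$. The Wronskian of $1,\theta^2,\dots,\theta^d$ does not vanish for $\theta>0$. Hence the $d$-parameter family $\theta\mapsto y-\gamma_{\mathbf u}(\theta)$ satisfies \eqref{eq:bilip} with $d-1$ in place of $d$. The image of $dy$ in the parameter space is a multiple of a measure in $\mc F_1$. Apply Proposition \ref{prop:key}(a) with $\alpha=1$ and $p=q=d$, and integrate in $x$.

For the second, use the family of all polynomials of degree at most $d$. Let $\mu$ be the image of $dx\,dy$ under $(x,y)\mapsto P_{x,y}$, where $P_{x,y}(t)=y-\gamma_{\mathbf u(x,y)}(x-t)$. If $P_{x,y}$ is within a small distance $r$ of $P_0$, then
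\[
|y-P_0(x)|\lesssim r,\qquad|P_0'(x)|\lesssim r,\qquad\|P_0'\|\gtrsim1 .
\]
Since $\deg P_0'\le d-1$, we get $\mu(B_r)\lesssim r^{\alpha}$ with $\alpha=1+\frac1{d-1}$. Apply Proposition \ref{prop:key}(b) with $p=q=d+1$. The amplitude $\chi_0(x-t)$ is allowed, because for each polynomial we may select in a Borel way an $x\in[0,1]$ that nearly maximizes the integral. This proves \eqref{eq:S0}.

\section{Entropy profiles}\label{sec:profile}

From now on $d\ge1$ and $1\le\alpha\le d+1$ are fixed. Let $\delta=2^{-n}$. For $a,t\in\R$, let $[t]_a$ be the left endpoint of the dyadic interval of length $2^{-\lfloor an\rfloor}\simeq\delta^a$ containing $t$. For $z=(a,b)=(a,b_0,\dots,b_d)$ with $a\geq 0$, define a function of $(u,t)\in\mc U\times[0,1)$ by
\[
Z_z:=\big(t_a,\ [h_u(t_a)]_{b_0},\ \dots,\ [h_u^{(d)}(t_a)]_{b_d}\big),\qquad t_a:=[t]_a .
\]
We number the coordinates of $z$ from $-1$ to $d$, and denote the basis vectors by $e_{-1},e_0,\dots,e_d$. We only use $z$ in
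\[
\Omega:=\{(a,b):a\ge0,\ \ b_i-b_{i+1}\le a\ \text{ and }\ b_d-b_i\le a\ \text{ for }0\le i<d\},
\]
a convex set closed under $\vee$. Write $X\preceq X'$ if each value of $X'$ occurs together with $O(1)$ values of $X$. Call $X$ and $X'$ \emph{equivalent} if $X\preceq X'\preceq X$.

\begin{lemma}\label{lem:stable}
Let $z=(a,b)$ and $z'$ belong to $\Omega$.
\begin{enumerate}
\item[(i)] Let $g=h_u-h_{u'}$. If $|g^{(i)}|\lesssim\delta^{b_i}$ for all $0\le i\le d$ at one point, then the same holds within distance $O(\delta^a)$ of that point, and $|g^{(d+1)}|\lesssim\delta^{\min_kb_k}$.
\item[(ii)] If $a'\ge a$, then $Z_{(a',b)}$ is equivalent to $(Z_{(a,b)},t_{a'})$.
\item[(iii)] $Z_{z\vee z'}\preceq(Z_z,Z_{z'})$. If $z\le z'$, then $Z_z\preceq Z_{z'}$, and each value of $Z_z$ occurs with $O(\delta^{-|z'-z|_1})$ values of $Z_{z'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound for $g^{(d+1)}$ follows from \eqref{eq:bilip}. The definition of $\Omega$ gives $b_i\le b_k+(k-i)a$ for $k\ge i$, and $b_i\le\min_kb_k+(d+1-i)a$. So (i) follows from Taylor's formula. Part (ii) is (i) applied between $t_a$ and $t_{a'}$. By (ii), part (iii) reduces to the case where $z,z'$ have the same first coordinate, and then it is a statement about nested dyadic intervals.
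\end{proof}

Let $M,\Lambda\ge0$. An \emph{$(M,\Lambda)$-configuration} consists of a sequence of scales $\delta=2^{-n}\to0$ and, for each of them, a measure $\mu\in\mc F_\alpha$ and Borel sets $F\subset\mc U$, $Y\subset F\times[0,1)$, such that
\[
\mu(F)\ge\delta^{M+o(1)},\qquad\inf_{u\in F}|\{t:(u,t)\in Y\}|\ge\delta^{\Lambda+o(1)} .
\]
Given a probability measure $\PP$ on $Y$ and a discrete random variable $X$, we write $\PP(X)$ for the probability of the value that $X$ takes at the sample point. Put $\inff(X):=\log_\delta\PP(X)$. If each value of $X'$ occurs with at most $N$ values of $X$, then $\mathbb E[\PP(X')/\PP(X,X')]\le N$. By Markov's inequality, with probability tending to one,
\begin{equation}\label{eq:info}
\inff(X)\le\inff(X,X')\le\inff(X')+\log_{1/\delta}N+o(1).
\end{equation}

\begin{proposition}\label{prop:profile}
Given an $(M,\Lambda)$-configuration, we can pass to a subsequence and find probability measures $\PP$ on $Y$ and a function $H:\Omega\to[0,\infty)$ such that $\inff(Z_z)\to H(z)$ in probability for every $z\in\Omega$. Moreover:
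\begin{enumerate}
\item[(P1)] $H$ is nondecreasing, and $|H(z)-H(z')|\le|z-z'|_1$.
\item[(P2)] $H(z\vee z')+H(z\wedge z')\le H(z)+H(z')$ whenever $z,z',z\wedge z'\in\Omega$.
\item[(P3)] $H(0,y\one)\ge\alpha y-M$ for $y\ge0$.
\item[(P4)] $\Theta(a):=H(a,\one)-H(0,\one)\ge a-\Lambda$ for $0\le a\le1$.
\item[(P5)] $Z_z$ takes at least $\delta^{-H(z)+o(1)}$ values on $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\PP^0$ by choosing $u$ according to the normalized measure $\mu|_F$, and then $t$ uniformly in the fiber of $Y$. Let $\inff^0$ be the corresponding information function. As $Z_z$ takes at most $\delta^{-C(z)}$ values, $\inff^0(Z_z)\le C(z)+1$ with probability tending to one.

Enumerate the rational points of $\Omega$. For each $k$, pigeonholing gives an event, of probability bounded below independently of $\delta$, on which $\inff^0(Z_z)$ is constant up to $1/k$ for each of the first $k$ points $z$. Let $k\to\infty$ slowly and pass to a diagonal subsequence. We get events of probability $\delta^{o(1)}$ on which $\inff^0(Z_z)$ converges uniformly to a constant $H(z)$, for each rational $z$. Let $\PP$ be $\PP^0$ conditioned on these events. For every $X$ we have
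\[
\PP(X)\le\delta^{-o(1)}\PP^0(X),\qquad\mathbb E_\PP[\PP^0(X)/\PP(X)]\le1 .
\]
Hence $\inff(X)-\inff^0(X)\to0$ in $\PP$-probability, which gives the convergence for rational $z$. Lemma \ref{lem:stable}(iii) and \eqref{eq:info} extend it to all $z\in\Omega$ and give (P1). Property (P5) is immediate.

Since $\PP\{\inff(Z_z)>C(z)+x\}\le\delta^x$, the Shannon entropy of $Z_z$ in base $1/\delta$ also tends to $H(z)$. So (P2) follows from submodularity of Shannon entropy and Lemma \ref{lem:stable}(iii).

A value of $Z_{(0,y\one)}$ confines $u$ to a set of diameter $O(\delta^y)$. Its $\PP^0$-probability is therefore at most $\delta^{\alpha y-M-o(1)}$, which is (P3). Finally, $Z_{(0,\one)}$ depends only on $u$, so
\[
\PP^0(Z_{(0,\one)},t_a)\le\delta^{a-\Lambda-o(1)}\,\PP^0(Z_{(0,\one)}).
\]
With Lemma \ref{lem:stable}(ii) this gives (P4).
\end{proof}

We call $H$ the \emph{profile} of the configuration. Put $\tau:=1-\Theta'$. Then $0\le\tau\le1$ and $\int_0^1\tau\le\Lambda$. By (P2),
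\begin{equation}\label{eq:time}
H(a',b)-H(a,b)\ge\Theta(a')-\Theta(a)\qquad\text{if }(a,b)\in\Omega,\ b\le\one,\ a\le a'\le1 .
\end{equation}

\section{Linearization of the profile}

Fix $1\le j\le d$ and, if $j<d$, numbers $b_{j+1}\ge\dots\ge b_d$. Throughout this section these last coordinates are frozen, and we regard $H$ as a function of $j+2$ variables. Consider the plane
\[
z(a,y):=(a,\ y+ja,\ y+(j-1)a,\ \dots,\ y,\ b_{j+1},\dots,b_d).
\]
Let $W$ be the open set of $(a,y)$ with $a>0$ and, if $j<d$, with $0<y-b_{j+1}<a$ and $b_i-b_{i+1}<a$ for $j<i<d$. For $(a,y)\in W$, the domain of $H$ agrees near $z=z(a,y)$ with $z+\mc C$, where
\[
\mc C:=\{\xi=(\xi_{-1},\xi_0,\dots,\xi_j):\xi_i-\xi_{i+1}\le\xi_{-1}\text{ for }0\le i<j\}.
\]

\subsection{Blow-ups}

The plane has measure zero, so Rademacher's theorem says nothing about transverse directions. Submodularity supplies what is missing.

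\begin{lemma}\label{lem:blowup}
For almost every $(a,y)\in W$, the function $H(z(\cdot,\cdot))$ is differentiable at $(a,y)$, and there is a sequence $r\to0$ along which
\[
H_r(\xi):=\frac{H(z+r\xi)-H(z)}r\ \longrightarrow\ \sigma\xi_{-1}+\sum_{i=0}^jm_i\xi_i
\]
locally uniformly on $\mc C$. Here $z=z(a,y)$, and $\sigma,m_0,\dots,m_j\in[0,1]$.
\end{lemma}

\begin{proof}
By (P2), each $-\partial_k\partial_lH$ with $k<l$ is a nonnegative measure in the interior of the domain. Let $\mathfrak m$ be their sum. Let $R\subset W$ be a closed rectangle, let $\xi$ be a small interior point of $\mc C$, and let $G$ be a fine mollification of $H$. On $R$ we have
\[
d\Big(\sum_{k=-1}^jk\,(\partial_kG)(z+\xi)\,dz_k\Big)=\sum_{k<l}(l-k)(\partial_k\partial_lG)(z+\xi)\,dz_k\wedge dz_l .
\]
Here $dz_{-1}\wedge dz_l=da\wedge dy$, and $dz_k\wedge dz_l=(l-k)\,da\wedge dy$ for $0\le k<l$. All terms on the right thus have the same sign. Stokes' theorem and (P1) give
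\[
\int_R\sum_{k<l}|\partial_k\partial_lG|(z(a,y)+\xi)\,da\,dy\lesssim_R1 .
\]
Let $\mc C_r$ be the interior of $\mc C\cap B(0,r)$. Integrate over $\xi$ in relatively compact open subsets of $\mc C_r$, remove the mollification by Fatou's lemma, and exhaust $\mc C_r$. We obtain
\[
\int_R\mathfrak m(z(a,y)+\mc C_r)\,da\,dy\lesssim_R r^{j+2}.
\]
Multiply by $r^{-j-1}$ and sum over small dyadic $r$. It follows that $\mathfrak m(z+\mc C_r)=o(r^{j+1})$ for almost every $(a,y)$.

Take such a point, at which moreover $H(z(\cdot,\cdot))$ is differentiable. By Arzel\`a--Ascoli, $H_r$ has a locally uniform limit along a sequence $r\to0$. The mixed derivatives of $H_r$ on $\mc C_L$ have mass at most $r^{-j-1}\mathfrak m(z+\mc C_{Lr})\to0$. As $\mc C$ is convex, the limit has the form $\sum_k\phi_k(\xi_k)$ with Lipschitz functions $\phi_k$ on $\R$. By differentiability along the plane,
\[
\phi_{-1}(a')+\sum_{i=0}^j\phi_i\big(y'+(j-i)a'\big)
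\]
is linear in $(a',y')$. The $j+2$ linear forms appearing here are pairwise independent. Differentiate, in the sense of distributions, in the $j+1\ge2$ directions that annihilate all the forms but the $k$-th. This gives $\phi_k^{(j+1)}=0$. A Lipschitz polynomial is affine, and the slopes lie in $[0,1]$ by (P1).
\end{proof}

\subsection{Constraints on the slopes}

For $P\in\R^2$ put $\pi_\theta(P)=P_1+\theta P_2$. The next lemma is the standard energy form of the theorems of Kaufman and Falconer.

\begin{lemma}\label{lem:planar}
Let $0\le D\le2$, $0\le\sigma\le1$, $K\ge1$ and $0<\rho<1/2$. Let $\nu_1,\nu_2$ be measures of mass at most one on fixed bounded subsets of $\R^2$ and $\R$, with $\nu_1(B_r)\le Kr^D$ and $\nu_2(B_r)\le Kr^\sigma$ for $r\ge\rho$. Then
\[
(\nu_1\times\nu_1\times\nu_2)\{(P,P',\theta):|\pi_\theta(P-P')|\le C\rho\}\lesssim_C K^2\rho^{\omega}\log(1/\rho)
\]
both for $\omega=\min\{D,\sigma\}$ and for $\omega=\min\{1,D+\sigma-1\}$.
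\end{lemma}

\begin{proof}
If $|P-P'|\simeq r\ge\rho$, the admissible $\theta$ lie in an interval of length $O(\rho/r)$. Summing $K^2r^D(\rho/r)^\sigma$ over dyadic $r$, with pairs closer than $\rho$ included in the first term, gives the first bound.

For the second, Plancherel's theorem bounds the left side by
\[
C'\rho\iint_{|\lambda|\le1/\rho}|\widehat{\nu_1}(\lambda,\lambda\theta)|^2\,d\lambda\,d\nu_2(\theta).
\]
The range $|\lambda|\le1$ contributes $O(\rho)$. On $|\lambda|\simeq L\ge1$, the image of $d\lambda\,d\nu_2$ gives mass $O(KL^{-\sigma})$ to unit balls. Since $\nu_1$ has bounded support, $|\widehat{\nu_1}|^2\lesssim|\widehat{\nu_1}|^2*(1+|\cdot|)^{-10}$. Also $\int_{B(0,L')}|\widehat{\nu_1}|^2\lesssim KL'^2L^{-D}$ for $L'\ge L$. So this range contributes $O(K^2\rho L^{2-D-\sigma})$. Now sum over dyadic $L\le1/\rho$.
\end{proof}

\begin{lemma}\label{lem:slopes}
The slopes in Lemma \ref{lem:blowup} satisfy, for $0\le i<j$,
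\begin{equation}\label{eq:chain}
m_{i+1}>0\ \Longrightarrow\ m_i\ge\sigma,\qquad\qquad m_{i+1}>1-\sigma\ \Longrightarrow\ m_i=1 .
\end{equation}
\end{lemma}

\begin{proof}
Put $D=m_i+m_{i+1}$. It suffices to show that $m_i\ge\omega$ for both values of $\omega$ in Lemma \ref{lem:planar}. Fix $\eta=1/N$ with $N$ a large integer. Then fix a small $r<a$ for which $H_r$ is within $\eta$ of its limit on $\mc C\cap B(0,10d)$. Set
\[
z^0=(a,b):=z-r(e_0+\dots+e_{i+1}),\qquad Z^0:=Z_{z^0},\qquad\rho:=\delta^r .
\]
Then $b_i-b_{i+1}=a$, and $b_{i+1}-b_{i+2}\le a-r$ if $i+1<d$. We let $\delta\to0$, and write $K$ for quantities of the form $\rho^{-O(\eta)}$.

On each atom of $Z^0$ choose a reference parameter $u_0$, put $g=h_u-h_{u_0}$, and define the bounded variables
\[
P:=\big(\delta^{-b_i}g^{(i)}(t_a),\ \delta^{-b_{i+1}}g^{(i+1)}(t_a)\big),\qquad\theta:=\delta^{-a}(t-t_a).
\]
By Lemma \ref{lem:stable}(i), $|g^{(i+2)}|\lesssim\delta^{b_i-2a+r}$ between $t_a$ and $t$. When $i+1=d$ this uses $\min_kb_k=b_d$ and $r<a$. Taylor's formula gives
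\begin{equation}\label{eq:proj}
\delta^{-b_i}g^{(i)}(t_{a+r})=\pi_\theta(P)+O(\rho).
\end{equation}

For $v\in\{\eta,2\eta,\dots,1\}$ let $X_v:=Z_{z^0+vr(e_i+e_{i+1})}$, and let $Z^1:=Z_{z^0+r(e_{-1}+e_i)}$. On an atom of $Z^0$, the values of $X_v$ correspond to nested rectangles in $P$ with sides $\simeq\rho^v$. The values of $t_{a+vr}$ correspond to nested intervals in $\theta$ of length $\simeq\rho^v$. By Proposition \ref{prop:profile}, Lemma \ref{lem:stable} and \eqref{eq:info}, with probability tending to one we have, for all these $v$,
\begin{equation}\label{eq:good}
\begin{aligned}
\PP(X_v\mid Z^0)&=\rho^{Dv+O(\eta)},&\PP(t_{a+vr}\mid Z^0)&=\rho^{\sigma v+O(\eta)},\\
\PP(X_1,t_{a+r}\mid Z^0)&=\rho^{D+\sigma+O(\eta)},\quad&\PP(Z^1\mid Z^0)&=\rho^{m_i+\sigma+O(\eta)}.
\end{aligned}
\end{equation}
Fix an atom of $Z^0$ on which \eqref{eq:good} holds with conditional probability at least $1/2$. Call its points satisfying \eqref{eq:good} \emph{good}.

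Let $\nu_1$ be the conditional law of $P$, restricted to the values of $X_1$ taken at good points. Let $\nu_2$ be the conditional law of $\theta$, restricted to the values of $t_{a+r}$ taken at good points. By the first line of \eqref{eq:good}, they satisfy the assumptions of Lemma \ref{lem:planar}.

Let $\mc Q$ be the set of cells $I\times J$ that contain $(\theta,\pi_\theta(P))$ for some good point. Here $I$ is the interval of a value of $t_{a+r}$, and $J$ belongs to a fixed tiling by intervals of length $\rho$. By \eqref{eq:proj}, $Z^1$ determines the cell up to $O(1)$ choices, so $\#\mc Q\le K\rho^{-m_i-\sigma}$. Let $S_{I,J}$ be the strip of those $P$ for which $\pi_\theta(P)$ is within $C\rho$ of $J$ for all $\theta\in I$.

At good points, \eqref{eq:good} shows that the joint probability of $(X_1,t_{a+r})$ is at most $K$ times the product of the two marginal probabilities. Therefore
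\[
\frac12\le K\sum_{\mc Q}\nu_2(I)\nu_1(S_{I,J})\le K\Big(\sum_{\mc Q}\nu_2(I)\Big)^{1/2}\Big(\sum_{\mc Q}\nu_2(I)\nu_1(S_{I,J})^2\Big)^{1/2}.
\]
The first sum on the right is at most $K\rho^{-m_i}$. For fixed $I$ the strips have bounded overlap, so Lemma \ref{lem:planar} bounds the second by $K\rho^\omega$. Hence $m_i\ge\omega-O(\eta)$, and $\eta$ was arbitrary.
\end{proof}

\section{Lower bounds for the profile}

For $b\in\R^{d+1}$, write $\Delta_i=b_i-b_{i+1}$ for $i<d$, and $\Delta_d=0$. We work on the compact subset
\[
\Sigma:=\{(a,b):1\ge a\ge\Delta_0\ge\dots\ge\Delta_{d-1}\ge0,\ \ b_d\ge0,\ \ b_0\le1\}
\]
of $\Omega$. Given $(\bar a,b)\in\Sigma$ and $0\le a\le\bar a$, let $b^a$ be the sequence with last entry $b_d$ and gaps $\min\{\Delta_i,a\}$. The path $a\mapsto(a,b^a)$ stays in $\Sigma$ and joins $(0,b_d\one)$ to $(\bar a,b)$. For $a>\Delta_0$, \eqref{eq:time} gives $\frac d{da}H(a,b^a)\ge\Theta'(a)$. The following lemma treats the rest of the path.

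\begin{lemma}\label{lem:growth}
Let $(\bar a,b)\in\Sigma$, $1\le j\le d$, $\Delta_j<\Delta_{j-1}$ and $\vartheta_0\ge0$. Assume that
\[
H(\bar a,b+ye_j)>H(\bar a,b)+\vartheta_0y
\]
for arbitrarily small $y>0$. Then for almost every $a\in(\Delta_j,\Delta_{j-1})$,
\[
\frac d{da}H(a,b^a)\ge\Theta'(a)+\frac{j(j+1)}2\cdot\begin{cases}1,&\text{if }\tau(a)\le\vartheta_0,\\1-\tau(a),&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
The function $\varphi(y)=H(\bar a,b+ye_j)$ is Lipschitz, so the set $\{\varphi'>\vartheta_0\}$ has positive measure in every interval $(0,\epsilon)$. By Fubini, it contains arbitrarily small $y$ such that Lemma \ref{lem:blowup} applies at
\[
z=z(a,b_j+y)=\big(a,\ b^a+y(e_0+\dots+e_j)\big)
\]
for almost every $a\in(\Delta_j+y,\Delta_{j-1}-y)$.

For such $a$ we have $z\le(\bar a,b+ye_j)$, with equality in the $j$-th coordinate. So (P2) gives
\[
H(z+re_j)-H(z)\ge\varphi(y+r)-\varphi(y),
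\]
and hence $m_j>\vartheta_0$. Also $\sigma\ge\Theta'(a)=1-\tau(a)$ by \eqref{eq:time}.

Iterating the first implication in \eqref{eq:chain} gives $m_i\ge\sigma$ for all $i<j$. If $\tau(a)\le\vartheta_0$, then $1\ge m_j>1-\sigma$, and iterating the second gives $m_i=1$ for all $i<j$. Now
\[
\frac{\partial}{\partial a}H(z(a,b_j+y))=\sigma+\sum_{i<j}(j-i)m_i .
\]
Integrate this over any compact subinterval of $(\Delta_j,\Delta_{j-1})$, and let $y\to0$.
\end{proof}

\subsection{A minimum principle}

Let $\psi\in[0,1]^{d+1}$ satisfy $\sum_i\psi_i=\alpha$, and put
\[
\zeta_i:=\sum_{k\le i}(\psi_k-w_k),\qquad\zeta:=\sum_{i=0}^d\zeta_i .
\]
Since $\psi_0+\dots+\psi_i\ge(i+1-s)_+$, we have $\zeta_i\ge0$. Also $\zeta_d=0$.

\begin{proposition}\label{prop:comparison}
For every $(a,b)\in\Sigma$,
\[
H(a,b)\ge a+\psi\cdot b-M-(1+\zeta)\Lambda .
\]
\end{proposition}

\begin{proof}
Fix $\eta>0$. Approximating $\tau$ in $L^1$ and adding a small constant, we find a Lipschitz function $\vartheta:[0,1]\to[0,1]$ with $\int\vartheta\le\Lambda+\eta$, such that $\mc E:=\{\tau>\vartheta\}$ has measure at most $\eta$. Choose $0<\epsilon\le\eta$ with $\epsilon\operatorname{Lip}(\vartheta)\le\eta$. With a large constant $C_0=C_0(d)$, define
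\[
\Xi(a,b):=\sum_i(\psi_i+\eta)b_i+\Theta(a)+\vartheta(a)\sum_{i<d}\zeta_i\min\{a-\Delta_i,\epsilon\}-\int_0^a\big(\zeta\vartheta+C_0\eta+C_01_{\mc E}\big).
\]
We will show that $H-\Xi$ attains its minimum over $\Sigma$ at a point with $a=0$. At such a point $b=y\one$, and (P3) gives $H-\Xi\ge-M-O(\eta)$. The proposition then follows from (P4) by letting $\eta\to0$.

Suppose that $(\bar a,b)$ is a minimum point with $\bar a>0$. Let $j\in\{0,\dots,d\}$ be the number of gaps equal to $\bar a$, so that $\Delta_j<\bar a$. Put
\[
\psi_i(a):=(1-\vartheta(a))\psi_i+\vartheta(a)w_i\in[0,1].
\]
We differentiate $\Xi$ along the path $(a,b^a)$ for $\Delta_j<a<\bar a$. In its third term, the summands with $i<j$ vanish. The others contribute at most $\vartheta\sum_{i\ge j}\zeta_i+O(\eta)$. Moreover $\sum_{i<j}\zeta_i=\sum_{i<j}(j-i)(\psi_i-w_i)$. So for $C_0$ large, almost everywhere,
\[
\frac d{da}\Xi(a,b^a)\le\Theta'(a)+1_{\mc E^c}(a)\sum_{i<j}(j-i)\psi_i(a)-\eta .
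\]
Minimality will be contradicted once we show that, for almost every $a<\bar a$ close to $\bar a$,
\begin{equation}\label{eq:goal}
\frac d{da}H(a,b^a)\ge\Theta'(a)+1_{\mc E^c}(a)\sum_{i<j}(j-i)\psi_i(a).
\end{equation}

For $j=0$ this is \eqref{eq:time}. Let $j\ge1$. For small $y>0$ the point $(\bar a,b+ye_j)$ lies in $\Sigma$. The move lowers $\Delta_{j-1}$ by $y$ and, if $j<d$, raises $\Delta_j$ by $y$. By minimality,
\[
H(\bar a,b+ye_j)-H(\bar a,b)\ge y\big(\psi_j+\eta+\vartheta(\bar a)(\zeta_{j-1}-\zeta_j)\big)=y\big(\psi_j(\bar a)+\eta\big).
\]
There are two cases.

If $j<s$, then $w_i=0$ for $i<j$. Outside $\mc E$ we thus have $\psi_i(a)\le1-\vartheta(a)\le1-\tau(a)$ for these $i$. Lemma \ref{lem:growth} with $\vartheta_0=0$ gives \eqref{eq:goal}.

If $j\ge s$, then $w_j=1$, so $\psi_j(\bar a)\ge\vartheta(\bar a)$. Apply Lemma \ref{lem:growth} with $\vartheta_0=\vartheta(\bar a)+\eta/2$. For $a\notin\mc E$ close to $\bar a$ we have $\tau(a)\le\vartheta(a)\le\vartheta_0$, and \eqref{eq:goal} follows because $\psi_i(a)\le1$.
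\end{proof}

\subsection{The number of occupied squares}

The value $H_0:=H(1,(1,0,\dots,0))$ measures how many $\delta$-squares in the plane are met by the configuration.

\begin{proposition}\label{prop:squares}
Let $1\le p\le q<\infty$ satisfy \eqref{eq:region} with $\le$ in place of $<$. Then
\[
H_0\ge2-p\Lambda-\frac pqM .
\]
\end{proposition}

\begin{proof}
Note that $(1,b)\in\Omega$ for all $b\in[0,1]^{d+1}$. Put $y_0=1$. For $1\le i\le d$, let $y_i$ be the largest $y\in[0,1]$ with $H(1,e_0+ye_i)=H_0$. Let $b$ be the largest nonincreasing convex sequence with $b_i\le y_i$ for all $i$. Then $b\ge e_0$ and $(1,b)\in\Sigma$. By (P1) and (P2), $H(1,b)=H_0$.

Suppose that $\Delta_j<\Delta_{j-1}$. Maximality of $b$ forces $b_j=y_j<1$. For small $y>0$ we get
\[
H(1,b+ye_j)\ge H(1,e_0+(y_j+y)e_j)>H_0 .
\]
By Lemma \ref{lem:growth} with $\vartheta_0=0$, the derivative of $H(a,b^a)$ on $(\Delta_j,\Delta_{j-1})$ is at least $(j+1)\Theta'(a)$. Integrating over $[0,1]$ yields $H_0\ge\Theta(1)+\sum_i\Theta(\Delta_i)$. Keep only the terms with $i<k$ and use (P4):
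\begin{equation}\label{eq:broad}
H_0\ge2-b_k-(k+1)\Lambda,\qquad1\le k\le d .
\end{equation}

Next apply Proposition \ref{prop:comparison} with $\psi=(1,w_0,\dots,w_{d-1})$. Here $\zeta_i=1-w_i$ and $\zeta=s$, so
\begin{equation}\label{eq:diag}
H_0\ge2+\sum_{k=1}^dw_{k-1}b_k-M-(s+1)\Lambda .
\end{equation}

Let $\beta=q/p\in[1,\alpha]$, and let $j$ be the least integer with $j\ge\max\{1,s\}$ and $\beta\le1+j-s$. Then $j\le d$. Set $c_k=w_{k-1}$ for $1\le k<j$, and $c_j=\beta-1-(j-1-s)_+$. Then $0\le c_j\le w_{j-1}$ and $\sum_kc_k=\beta-1$. Add $c_k$ times \eqref{eq:broad}, for $1\le k\le j$, to \eqref{eq:diag}. The $b_k$ are left with nonnegative coefficients, and we obtain
\[
\beta H_0\ge2\beta-M-\Big(s+1+\sum_{k=1}^j(k+1)c_k\Big)\Lambda .
\]
Since $\sum_{k<j}(j-k)c_k=\kappa_{j-1}$ and $\kappa_j=\kappa_{j-1}+j-s$, the bracket equals $(j+1)\beta-\kappa_j$. By the $j$-th condition in \eqref{eq:region}, this is at most $q$. Divide by $\beta$.
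\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:final}

\subsection{The bound with a small loss}

Let $p,q$ be as in part (a). Let $E$ be a nonempty union of dyadic $\delta$-squares, and let $F$ be the set of $u$ with $|\{t\in[0,1):(t,h_u(t))\in E\}|\ge\lambda$. We claim that
\begin{equation}\label{eq:rwt}
\lambda\,\mu(F)^{1/q}\lesssim_\epsilon\delta^{-\epsilon}|E|^{1/p}.
\end{equation}
Otherwise $\lambda\mu(F)^{1/q}\ge\delta^{-\epsilon}|E|^{1/p}$ for a sequence of examples with $\delta\to0$. Since $|E|\ge\delta^2$, we may assume that $\lambda=\delta^{\Lambda+o(1)}$ and $\mu(F)=\delta^{M+o(1)}$ for finite $\Lambda,M$. The sets
\[
Y=\{(u,t):u\in F,\ (t,h_u(t))\in E\}
\]
form an $(M,\Lambda)$-configuration, on which $Z_{(1,e_0)}$ takes $O(\delta^{-2}|E|)$ values. By (P5) and Proposition \ref{prop:squares},
\[
|E|\ge\delta^{2-H_0+o(1)}\ge\delta^{o(1)}\lambda^p\mu(F)^{p/q},
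\]
a contradiction.

Now define
\[
A_\delta f(u):=\frac1\delta\int_0^1\int_{|y|\le\delta}|f(t,h_u(t)+y)|\,dy\,dt,
\]
and let $\|f\|_p=1$. Let $\tilde f$ be equal, on each dyadic $\delta$-square, to the mean of $|f|$ over a fixed large dilate of that square. The curves have bounded slopes, so $A_\delta f(u)\lesssim\int_0^1\tilde f(t,h_u(t))\,dt$. Also $\|\tilde f\|_p\lesssim1$ and $\tilde f\lesssim\delta^{-2}$.

The part where $\tilde f\le1$ contributes $O(1)$. The rest splits into $O(\log(1/\delta))$ dyadic level sets $E$. For each of them we sum \eqref{eq:rwt} over dyadic $\lambda\in[\delta^2,1]$; smaller $\lambda$ contribute $O(\delta^2)$, which is $O(|E|^{1/p})$. This shows that $\|A_\delta f\|_{L^q(\mu)}\lesssim_\epsilon\delta^{-\epsilon}$ for $\delta\le1$. For $\delta\ge1$, H\"older's inequality gives $A_\delta f\lesssim1$. Part (a) follows, since
\[
|AQ_kf|\lesssim\sum_{l\ge0}2^{-10l}A_{2^{l-k}}f .
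\]

\subsection{High frequency decay}

Assume that $\alpha>1$. Fix a constant $K$ that is large in terms of $h$. Let $J$ range over the dyadic intervals in $[0,1)$ of length $2^{-\lfloor n/2\rfloor}\simeq\delta^{1/2}$, and let $t_J$ be the left endpoint of $J$. Say that $u'$ is \emph{tangent to $u$ over $J$} if $g=h_u-h_{u'}$ satisfies
\[
|g(t_J)|\le K^2\delta,\qquad|g'(t_J)|\le K\delta^{1/2}.
\]
Given $c>0$, call $(u,J)$ \emph{heavy} if the set of such $u'$ has $\mu$-measure at least $\delta^{1+c}$, and \emph{light} otherwise.

\begin{lemma}\label{lem:heavy}
There is $c>0$ such that, for all small $\delta$ and all $\mu\in\mc F_\alpha$,
\[
\sum_J|J|\,\mu\{u:(u,J)\text{ is heavy}\}\le\delta^c .
\]
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $\delta\to0$. Keep those $u$ whose heavy intervals have total length $\gtrsim\delta^c$. Together with their heavy intervals they form a $(c,c)$-configuration.

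Take $z=(\frac12,(1,\frac12,0,\dots,0))\in\Sigma$. For each $J$, the variable $Z_z$ takes $O(\delta^{-1-c})$ values on heavy pairs, because $\mu$ has bounded mass. So $H(z)\le\frac32+c$ by (P5). On the other hand, apply Proposition \ref{prop:comparison} with any admissible $\psi$ that has $\psi_0=1$ and $\psi_1=\min\{1,\alpha-1\}$. It gives
\[
H(z)\ge\tfrac32+\tfrac12\psi_1-(2+\zeta)c .
\]
For small $c$ these two bounds are incompatible.
\end{proof}

We now prove that for some $c'>0$,
\begin{equation}\label{eq:decay}
\|AQ_kf\|_{L^1(\mu)}\lesssim2^{-c'k}\|f\|_\infty .
\end{equation}
Absorbing a unimodular function of $u$ into $\chi$, it suffices to bound $\int AQ_kf\,d\mu$. We may assume that $k$ is large. Take $\delta\simeq2^{-(1-\epsilon)k}$, where $(1-\epsilon)(1+c)=1+c/2$. Let $\varphi_J$ be a smooth partition of unity on $[0,1]$, with $\varphi_J$ adapted to $3J$. By Lemma \ref{lem:heavy}, the heavy pairs contribute $O(\delta^c\|f\|_\infty)$. The light pairs contribute $\iint f\sum_JG_J$, where
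\[
G_J(t,y):=\int_{\{u:(u,J)\text{ light}\}}2^k\phi\big(2^k(h_u(t)-y)\big)\chi(u,t)\varphi_J(t)\,d\mu(u).
\]
Outside a fixed bounded set, $\sum_JG_J$ has $L^1$ norm $O(2^{-k})$. It is therefore enough to estimate its $L^2$ norm. We have
\[
\Big\|\sum_JG_J\Big\|_2^2\lesssim\sum_J\int_{\{u:(u,J)\text{ light}\}}\int|\mc I_J(u,u')|\,d\mu(u')\,d\mu(u),
\]
where, with $g=h_u-h_{u'}$,
\[
\mc I_J(u,u'):=\int2^k(\phi*\phi)(2^kg(t))\,\chi(u,t)\overline{\chi(u',t)}\varphi_J(t)^2\,dt .
\]

Suppose first that $|g'(t_J)|>K\delta^{1/2}$. Then $|g'|\gtrsim\delta^{1/2}$ on $3J$. Write $\phi*\phi$ in terms of its Fourier transform and integrate by parts in $t$. Each step gains $(2^k\delta)^{-1}\simeq2^{-\epsilon k}$, so $\mc I_J=O(2^{-10k})$.

Suppose next that $|g'(t_J)|\le K\delta^{1/2}$ and $|g(t_J)|>K^2\delta$. Then $|g|\ge\delta$ on $3J$, and the same bound follows from the decay of $\phi*\phi$.

In the remaining case $u'$ is tangent to $u$ over $J$. Such $u'$ have measure less than $\delta^{1+c}$, and $|\mc I_J|\lesssim2^k|J|$. Altogether,
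\[
\Big\|\sum_JG_J\Big\|_2^2\lesssim2^k\delta^{1+c}\simeq2^{-ck/2},
\]
which proves \eqref{eq:decay}.

Finally, let $p\le q$ satisfy \eqref{eq:region}; this forces $\alpha>1$. For small $\varsigma>0$, define $p_1,q_1$ by
\[
\Big(\frac1p,\frac1q\Big)=(1-\varsigma)\Big(\frac1{p_1},\frac1{q_1}\Big)+\varsigma\,(0,1).
\]
Then $1\le p_1\le q_1<\infty$, and $(p_1,q_1)$ still satisfies \eqref{eq:region}. Interpolating part (a) at $(p_1,q_1)$ with \eqref{eq:decay} gives part (b). This completes the proof of Proposition \ref{prop:key}. \qed

\end{document}
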